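\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{question}{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\FF}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\fg}{\mathfrak g}\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\Aut}{Aut}
\newcommand{\dR}{\mathrm{dR}}\newcommand{\nc}{\mathrm{nc}}

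\begin{document}
\title[$p$-curvature of a summand]{$p$-curvature of a direct summand
of a Gauss-Manin connection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that any direct summand of a Gauss-Manin connection with vanishing
$p$-curvatures has unitary monodromy. We deduce Grothendieck's $p$-curvature
conjecture for all connections of geometric origin whose monodromy has
traces in $\QQ$ or in an imaginary quadratic field, and Katz's conjecture
for the semisimple connections of geometric origin whose monodromy group
has no compact factor. No assumption is made on algebraic cycles or on
motivic Galois groups.
\end{abstract}
\maketitle

\section*{Introduction}

Let $f:X\to S$ be a smooth projective morphism to a smooth connected
complex variety, let $H=H^n_{\dR}(X/S)$ be equipped with its Gauss-Manin
connection, and let $V$ be a direct summand of $H$. Grothendieck's
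conjecture predicts that $V$ has finite monodromy as soon as almost all its
$p$-curvatures vanish.

N.~Katz \cite{Katz72} proved this for $V=H$, and for suitable summands cut
out by a finite group of automorphisms of $X/S$. In characteristic $p$, the
Cartier isomorphism identifies the graded $p$-curvature of $H$ with its
Kodaira-Spencer map. If the latter vanishes, the monodromy is unitary, and
it is then finite because it preserves a lattice. To apply this argument to
$V$, one needs a projector which commutes with the Cartier isomorphism. A
projector given by an algebraic correspondence does so, but in general one
only has a horizontal projector. We therefore consider the following

\begin{question}
What do the $p$-curvatures of $V$ say about its monodromy, when $V$ is not
known to be cut out by algebraic cycles?
\end{question}

Our answer is the Main Theorem of \S\ref{subsec:main}. It has the following
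consequences for connections of geometric origin
(Definition~\ref{def:geom}), and in particular for all summands of $H$.

\begin{enumerate}
\item A semisimple connection of geometric origin with vanishing
$p$-curvatures has unitary monodromy. More precisely, unitarity is
\emph{equivalent} to the vanishing of the $p$-curvatures at the primes of
degree one of some ring of definition (Corollary~\ref{cor:unitary}).
\item Grothendieck's conjecture holds for every connection of geometric
origin whose monodromy has traces in $\QQ$ or in an imaginary quadratic
field (Theorem~\ref{th:Grothendieck}). In particular, it holds for
\emph{every sub-local system of $R^nf_*\QQ$}.
\item In the semisimple case, the $p$-curvatures span at least the
non-compact part of the Lie algebra of the differential Galois group. This
proves the conjecture of \cite{Katz82} when there is no compact factor
(Theorem~\ref{th:Katz}).
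\end{enumerate}

We do not prove Grothendieck's conjecture for all summands of $H$. The case
that remains is that of a unitary summand having a non-unitary Galois
conjugate (see Remark~\ref{rem:left}).

The conjecture for summands is stated as an open problem in \cite{Litt} and
in \cite{EG26}. Y.~Andr\'e \cite[\S16]{Andre} proved it, together with
Katz's conjecture, under a connectedness assumption on motivic Galois
groups, which is not known in general. H.~Esnault and M.~Groechenig
\cite[\S8]{EG26} gave a criterion in terms of $F$-crystals and integral
structures, and applied it to the summands which are \emph{privileged} with
respect to the other ones. R.~Krishnamoorthy and M.~Sheng \cite{KS} showed
that, over a curve, summands are periodic under the Higgs-de~Rham flow. To
our knowledge, none of the three statements above was known without an
additional hypothesis. The analogue of the first one for rigid connections
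on a projective variety is due to Esnault and Groechenig \cite{EG20}, and
we borrow from them the strategy of looking for primes at which Frobenius
fixes the connection. Their way of finding such primes uses rigidity. Ours
goes as follows.

\begin{enumerate}
\item[(a)] We do not try to control a single projector, but the algebra $A$
of all horizontal endomorphisms of $H$. By Deligne's theorem of the fixed
part, $A$ is the image of the cohomology of a smooth projective variety. It
is thus stable under the crystalline Frobenius of a fibre, which permutes
its primitive central idempotents.
\item[(b)] After a level structure is added, no quotient of two Frobenius
eigenvalues is a nontrivial root of unity. This is the neatness argument
from Serre's theory of Frobenius tori \cite{Serre}, and we transfer it to
crystalline cohomology by the theorem of Katz and Messing \cite{KM}. At a
prime of degree one Frobenius is linear, so the permutation is trivial.
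\item[(c)] Katz's formula then holds on each isotypic component of $H$.
\end{enumerate}

\section{Isotypic components and their $p$-curvatures}

\subsection{Models and $p$-curvatures}\label{subsec:models}
By a \emph{connection} on $S$ we mean an algebraic vector bundle $V$ with
an integrable connection $\nabla$. We call it \emph{unitary} if its
monodromy preserves a positive definite Hermitian form.

A \emph{model} of $(S,V)$ consists of a finitely generated subring
$R\subset\CC$, a smooth $R$-scheme $S_R$ with geometrically connected
fibres and a connection $V_R$ on $S_R/R$, which give back $(S,V)$ over
$\CC$. Two models become isomorphic over a larger ring. A closed point $x$
of $\Spec R$ has a finite residue field $\kappa(x)$. We always denote its
characteristic by $p$, and we set $\deg x=[\kappa(x):\FF_p]$. The
$p$-curvature of the fibre $(S_x,V_x)$ associates to a vector field $D$ the
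$\cO$-linear endomorphism
\[
\psi_x(D)=(\nabla_D)^p-\nabla_{D^p}.
\]
It is $p$-linear in $D$.

\begin{definition}
We say that $V$ has \emph{vanishing $p$-curvatures} (resp.\ \emph{vanishing
$p$-curvatures in degree one}) if, for some model, $\psi_x=0$ for every
closed point $x$ (resp.\ for every closed point $x$ of degree one).
\end{definition}

Since $R$ can be localized, the first condition is the usual hypothesis of
Grothendieck's conjecture. Both conditions persist when $R$ is enlarged,
and they pass to subquotients, duals and tensor products. Points of degree
one always exist: by the Nullstellensatz, $R$ maps to $\cO_k[1/N]$ for some
number field $k$ and some $N\geq1$, and infinitely many primes split
completely in $k$.

If $\gamma$ is a map from vector fields to endomorphisms of a bundle, its
\emph{exponent} $\nu(\gamma)$ is the least $\nu\geq1$ such that
$\gamma(D_1)\cdots\gamma(D_\nu)=0$ for all $D_1,\dots,D_\nu$. Thus
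$\nu(\gamma)=1$ means $\gamma=0$.

\subsection{The algebra of horizontal endomorphisms}
Let $f:X\to S$ be smooth and projective, of pure relative dimension $d$,
with $S$ quasi-projective, and let $0\leq n\leq2d$. The connection
$H=H^n_{\dR}(X/S)$ has regular singularities, so it has the same subobjects
and the same endomorphisms as its local system \cite{Deligne70}. It is
semisimple \cite[4.2.6]{Deligne71}.

We set $A=\End(H,\nabla)$ and we denote by $e_1,\dots,e_r$ the primitive
central idempotents of $A$. The \emph{isotypic components} of $H$ are the
$E_i=e_iH$. Each $E_i$ is a direct sum of copies of an irreducible
connection $V_i$. This decomposition is not affected by restriction to a
dense open set $U\subset S$, because $\pi_1(U)\to\pi_1(S)$ is onto.

Let $s\in S$ and let $Y$ be a smooth projective compactification of
$X\times_SX$. Restriction, K\"unneth projection and Poincar\'e duality
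define a map
\begin{equation}\label{eq:rho}
\rho:H^{2d}_{\dR}(Y)\longrightarrow H^{2d}_{\dR}(X_s\times X_s)
\longrightarrow H^{2d-n}_{\dR}(X_s)\otimes H_s\simeq\End(H_s),
\end{equation}
where $a\otimes b$ corresponds to $u\mapsto\Tr(u\cup a)\,b$. The theorem of
the fixed part \cite[4.1.1, 4.1.2]{Deligne71}, applied to
$X\times_SX\to S$, gives the following.

\begin{theorem}[Deligne]\label{th:fixed}
Evaluation at $s$ identifies $A$ with the image of $\rho$. The Hodge
decomposition of $\End(H_s)$ induces a grading $A=\bigoplus_kA^{k,-k}$,
which does not depend on $s$.
\end{theorem}

We denote by $F^\bullet$ the Hodge filtration and by
$\theta:\gr^w_FH\to\gr^{w-1}_FH\otimes\Omega^1_S$ the Kodaira-Spencer map.
The next lemma is classical.

\begin{lemma}\label{lem:Hodge}
Each $e_i$ has type $(0,0)$, so that $\theta$ restricts to a map $\theta_i$
on $\gr_FE_i$. One has $\theta_i=0$ if and only if $V_i$ is unitary.
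\end{lemma}

\begin{proof}
The grading of $A$ defines an action of $\CC^*$ by algebra automorphisms.
This action permutes the $e_i$, hence fixes them, as $\CC^*$ is connected.
So $e_i$ has type $(0,0)$, and $E=E_i$ inherits a $C^\infty$ Hodge
decomposition $E=\bigoplus_wE^w$, with $E^w\subset H^{w,n-w}$. A
polarization of $H$ gives a flat Hermitian form $Q$ on $E$, for which this
decomposition is orthogonal and $(-1)^wQ$ is positive definite on $E^w$.

If $\theta_i=0$, the $F^wE$ are flat subbundles, and so are the
$E^w=F^wE\cap(F^{w+1}E)^\perp$. The positive definite form
$\bigoplus_w(-1)^wQ_{|E^w}$ is then flat.

Conversely, let $h$ be a flat positive definite Hermitian form on $E$.
Write $h(u,v)=Q(Cu,v)$ with $C\in e_iA$, and let $C_0\in e_iA$ be the
component of type $(0,0)$ of $C$. For nonzero $u\in E^w$ we have
\[
Q(C_0u,u)=Q(Cu,u)>0.
\]
The eigenvalues of $C_0$ on $E^w$ are thus real, nonzero and of sign
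$(-1)^w$. Being horizontal, $C_0$ commutes with $\theta_i$. As it has no
common eigenvalue on $\gr^w_FE$ and $\gr^{w-1}_FE$, we get $\theta_i=0$.
\end{proof}

\subsection{Statement of the main theorem}\label{subsec:main}

\begin{maintheorem}
There exists a model of $(S,V_1,\dots,V_r)$, over a ring $R$, with the
following property. For every closed point $x$ of $\Spec R$ there is a
permutation $\pi_x$ of $\{1,\dots,r\}$ such that
\begin{enumerate}
\item for each $i$, the $p$-curvature of $V_{\pi_x(i)}$ at $x$ has exponent
$\nu(\theta_i)$;
\item the order of $\pi_x$ divides $\deg x$.
\end{enumerate}
In particular, if $x$ is any point of degree one, the $p$-curvature of
$V_i$ at $x$ vanishes if and only if $V_i$ is unitary.
\end{maintheorem}

The last assertion follows from the first two and from
Lemma~\ref{lem:Hodge}. Once the model is chosen, a single prime of degree
one therefore decides which summands are unitary.

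\begin{example}\label{ex:five}
Take $n=1$ and the family of curves $y^5=z(z-1)(z-t)$. The $V_i$ are the
four eigenspaces of $\mu_5$, indexed by $i\in(\ZZ/5\ZZ)^*$. They have rank
two and their local systems are Galois conjugate. Two of them have Hodge
numbers $(1,1)$ and infinite monodromy. The other two have a single Hodge
type, so they are unitary, again with infinite monodromy. The permutation
$\pi_x$ is multiplication by $p$, and the $p$-curvature of a unitary
summand vanishes exactly when $p\equiv\pm1\bmod5$. If $R$ contains the
fifth roots of unity, this is the case at all points of degree one.
\end{example}

\section{Proof of the main theorem}

\subsection{Choice of the model}\label{subsec:choice}
The exponents in the statement can be computed on any dense open set, so we
may shrink $S$. We choose $s\in S$ such that each $\theta_i$ has exponent
$\nu(\theta_i)$ on the fibre at $s$. We then assume that $S$ is affine,
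that it has \'etale coordinates $t_1,\dots,t_m$ vanishing at $s$, and that
the bundles $\gr^w_FE_i$ are free. We write $\partial_a$ for
$\partial/\partial t_a$.

By spreading out, we find a finitely generated subring $R\subset\CC$,
smooth over $\ZZ$, which satisfies the following conditions.

\begin{enumerate}
\item[(M1)] The data $S$, $t_a$, $s$, $f$, $Y$ and $X_s\times X_s\to Y$ are
defined over $R$, and so are the connected components of $X_s$. The scheme
$S_R$ is affine, with geometrically connected fibres, and the $t_a$ are
\'etale coordinates on $S_R/R$ vanishing along $s$. The morphisms
$X_R\to S_R$ and $Y_R\to\Spec R$ are smooth and projective.
\item[(M2)] The Hodge and de~Rham cohomology sheaves of $X_R/S_R$ are
locally free and commute with base change, and the Hodge to de~Rham
spectral sequence degenerates at $E_1$.
\item[(M3)] The $e_i$ are horizontal filtered endomorphisms of $H_R$, and
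$E_{i,R}$ is a direct sum of copies of a model of $V_i$. The module $H_R$
has a basis $(u_j)$, with weights $w_j\in\{0,\dots,n\}$, such that each
$u_j$ belongs to one of the $E_{i,R}$ and $F^wH_R$ is spanned by the $u_j$
with $w_j\geq w$.
\item[(M4)] On each fibre $S_x$, the map $\theta_i$ has exponent
$\nu(\theta_i)$.
\item[(M5)] The integer $3\cdot(2d+1)!$ is invertible in $R$.
\end{enumerate}
For (M4), it is enough to invert the value at $s$ of a suitable matrix
entry of a product of $\nu(\theta_i)-1$ operators $\theta_i(\partial_a)$.

Let $\Lambda$ be the lisse $\ZZ_3$-sheaf on $\Spec R$ given by the $n$-th
\'etale cohomology of the fibres of $X_{s,R}$, modulo torsion. The finite
sheaf $\Lambda/3\Lambda$ becomes constant on a connected finite \'etale
cover of $\Spec R$. As $R$ is normal, the ring of this cover is a domain,
and it embeds in $\CC$ over $R$. Replacing $R$ by this ring preserves the
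previous conditions, and gives in addition:
\begin{enumerate}
\item[(M6)] The sheaf $\Lambda/3\Lambda$ is constant.
\end{enumerate}

From now on we fix a closed point $x$ of $\Spec R$. Let $W=W(\kappa(x))$ be
the ring of Witt vectors, $\sigma$ its Frobenius, and $L=W[1/p]$. Choose
\'etale coordinates of $R/\ZZ$ near $x$, and lift their values at $x$ to
elements of $W$ which are algebraically independent over $\QQ$. This is
possible since $pW$ is uncountable. Hensel's lemma gives a homomorphism
$R\to W$ lifting $x$. It is injective, because $R$ is a domain which is
algebraic over the ring generated by the coordinates. The fraction field
$K$ of $R$ is thus a subfield of both $\CC$ and $L$.

\subsection{Frobenius on one fibre}
Set $H_0=H^n_{\dR}(X_{s,K})\otimes_KL$. Recall that the de~Rham cohomology
of a smooth projective $W$-scheme is the crystalline cohomology of its
special fibre, compatibly with morphisms, cup products and Chern classes
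(see \cite[\S7]{BO78} and \cite{BO83}). It therefore carries a
$\sigma$-linear Frobenius $\varphi$, which is bijective once $p$ is
inverted.

\begin{proposition}\label{prop:perm}
There is a permutation $\pi_x$ of $\{1,\dots,r\}$ such that, on $H_0$,
\[
\varphi\circ e_i(s)\circ\varphi^{-1}=e_{\pi_x(i)}(s)\quad\text{for all }i.
\]
Its order divides $\deg x$.
\end{proposition}

\begin{proof}
We normalize $\Tr$ so that the class of a point has trace $1$. The map
\eqref{eq:rho} is then defined over $K$. Let $B$ be its image over $K$. By
Theorem~\ref{th:fixed} we have $B\otimes_K\CC=A$. Hence $B$ is a subalgebra
of $\End(H_{s,K})$, it contains the $e_i(s)$, which are defined over $K$,
and its centre is $\bigoplus_iKe_i(s)$. Extending scalars to $L$, we see
that the image of $\rho_L$ is a subalgebra $B_L\subset\End(H_0)$ with
centre
\[
Z=\textstyle\bigoplus_iL\,e_i(s).
\]

Restriction and K\"unneth projection commute with Frobenius. Let $\eta$ be
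the Chern class of a relatively ample line bundle on $X_{s,R}$. The
restrictions of $\eta^d$ to the connected components of $X_s$ form a basis
of its cohomology in degree $2d$. They have integral traces, and $\varphi$
multiplies them by $p^d$. Thus $\Tr\circ\varphi=p^d\,\sigma\circ\Tr$, and
\[
\Tr(u\cup\varphi a)\,\varphi b
=p^d\,\varphi\bigl(\Tr(\varphi^{-1}u\cup a)\,b\bigr).
\]
In other words,
$\rho_L(\varphi c)=p^d\,\varphi\circ\rho_L(c)\circ\varphi^{-1}$ for every
class $c$ on $Y_L$. Conjugation by $\varphi$ is therefore a ring
automorphism of $B_L$. It permutes the primitive central idempotents, and
this defines $\pi_x$.

The operator $\phi=\varphi^{\deg x}$ is $L$-linear. By the theorem of Katz
and Messing \cite[Th.~1]{KM}, its characteristic polynomial $P$ on $H_0$
has integer coefficients, and is equal to that of the geometric Frobenius
of $x$ on the stalk of $\Lambda$. By (M6), the latter operator is congruent
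to the identity modulo $3$. The roots of $P$ in $\overline\QQ_3$ thus lie
in the multiplicative group $1+3\overline\ZZ_3$. This group is
torsion-free, since $v_3(\zeta-1)\leq1/2$ for every root of unity
$\zeta\neq1$. So no quotient of two roots of $P$ is a root of unity other
than $1$. This is a property of the polynomial $P\in\QQ[T]$, and it holds
for its roots in $\overline L$ as well.

The eigenvalues of the conjugation by $\phi$ on $\End(H_0)$ are the
quotients of two roots of $P$. On the stable subspace $Z$, this conjugation
is given by the permutation matrix of $\pi_x^{\deg x}$. That matrix is
diagonalizable and its eigenvalues are roots of unity. They are thus all
equal to $1$, and $\pi_x^{\deg x}$ is the identity.
\end{proof}

\subsection{Frobenius on the family}
Let $\widehat\cO$ be the $p$-adic completion of $\cO(S_R)\otimes_RW$, and
let $\widehat H=\bigoplus_i\widehat E_i$ be the extension of $H_R$ to
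$\widehat\cO$. We extend $\sigma$ to the lift of Frobenius on $\widehat\cO$
determined by $\sigma(t_a)=t_a^p$. For each closed point $y$ of $S_x$,
there is a unique lift $\tau_y:\widehat\cO\to W(\kappa(y))$ of $y$ which
commutes with Frobenius, called its Teichm\"uller lift. Since the $t_a$
vanish along $s$, the section $s$ is such a lift.

The module $\widehat H$ is the relative crystalline cohomology of $X_x$
over $\widehat\cO$. It is thus equipped with a horizontal map
\[
\Phi:\sigma^*\widehat H\longrightarrow\widehat H,
\]
whose specialization at each $\tau_y$ is the crystalline Frobenius of $X_y$
(see \cite[\S7]{BO78} and \cite{Katz73}). We write
$\varphi(u)=\Phi(\sigma^*u)$.

\begin{lemma}\label{lem:family}
We have $\varphi(\widehat E_i)\subset\widehat E_{\pi_x(i)}$ for all $i$.
\end{lemma}

\begin{proof}
The map $\Phi\circ\sigma^*e_i-e_{\pi_x(i)}\circ\Phi$ is horizontal, and it
vanishes at $s$ by Proposition~\ref{prop:perm}. Since $W$ has
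characteristic zero, the differential equation satisfied by its matrix
shows that the Taylor expansion of this matrix in $W[[t_1,\dots,t_m]]$ is
zero. The expansion map $\widehat\cO\to W[[t_1,\dots,t_m]]$ is injective
modulo $p$, because $S_x$ is integral. It is then injective, as its source
is $p$-adically separated and its target has no $p$-torsion.
\end{proof}

We now use the following result (\cite{Mazur}, see also \cite[\S8]{BO78}).

\begin{theorem}[Mazur]\label{th:Mazur}
Let $M$ be the $n$-th de~Rham cohomology of a smooth projective scheme over
the Witt ring of a finite field of characteristic $p>n$. Assume that the
Hodge cohomology groups of this scheme are torsion-free. Then
$\varphi(F^wM)\subset p^wM$ for $0\leq w\leq n$, and the elementary
divisors of $\varphi$ are the $p^w$, with multiplicity the rank of
$\gr^w_FM$.
\end{theorem}

\begin{lemma}\label{lem:basis}
The elements $b_j=p^{-w_j}\varphi(u_j)$ belong to $\widehat H$. Those for
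which $u_j\in E_{i,R}$ form a basis of $\widehat E_{\pi_x(i)}$.
\end{lemma}

\begin{proof}
By (M2) and (M5), Theorem~\ref{th:Mazur} applies at every $\tau_y$. An
element of $\widehat\cO$ whose values at all the $\tau_y$ are divisible by
$p$ is divisible by $p$, since $S_x$ is reduced. By induction, the same
holds for $p^w$. Hence $b_j\in\widehat H$.

At each $\tau_y$, the determinant of $\varphi$ has valuation $\sum_jw_j$.
The determinant of the family $(b_j)$ is thus nonzero at every closed point
of $S_x$, so it is a unit of $\widehat\cO$, and $(b_j)$ is a basis of
$\widehat H$. By Lemma~\ref{lem:family}, we have
$b_j\in\widehat E_{\pi_x(i)}$ when $u_j\in E_{i,R}$. The last assertion
follows, as $\pi_x$ is a bijection.
\end{proof}

\subsection{Computation of the $p$-curvature}
What follows is the local form of Katz's formula \cite[Th.~3.2]{Katz72}, as
it appears in the inverse Cartier transform of Ogus and Vologodsky
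\cite{OV}. We fix $i$, and we only consider the indices $j,k$ of the basis
vectors which belong to $E_{i,R}$.

Write $\nabla_{\partial_a}u_j=\sum_kc^a_{kj}u_k$. By Griffiths
transversality, $c^a_{kj}=0$ unless $w_k\geq w_j-1$. The matrix $\Theta_a$
of $\theta_i(\partial_a)$ has entries $c^a_{kj}$ when $w_k=w_j-1$, and $0$
otherwise. Since $\Phi$ is horizontal and
$\sigma^*dt_a=p\,t_a^{p-1}dt_a$, we have
\[
\nabla_{\partial_a}b_j
=t_a^{p-1}\sum_kp^{\,1+w_k-w_j}\,\sigma(c^a_{kj})\,b_k.
\]
Let $N_a$ be the matrix on $S_x$ obtained by raising each entry of
$\Theta_a$ to the $p$-th power. Modulo $p$, and in the basis $(b_j)$, the
connection on $E_{\pi_x(i)}$ is then
\[
\nabla_{\partial_a}=\partial_a+t_a^{p-1}N_a.
\]

The entries of $N_a$ are killed by $\partial_a$, so the matrix
$t_a^{p-1}N_a$ and its successive derivatives commute with each other.
Moreover $\partial_a^p=0$, and $N_a^p=0$ because $p>n$. Jacobson's formula
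gives
\[
\psi_x(\partial_a)
=\bigl(t_a^{p-1}N_a\bigr)^p+\partial_a^{p-1}\bigl(t_a^{p-1}\bigr)N_a
=(p-1)!\,N_a=-N_a.
\]
Raising to the $p$-th power is an injective ring endomorphism of
$\cO(S_x)$. A product of matrices $N_a$ therefore vanishes on $S_x$ if and
only if the corresponding product of matrices $\Theta_a$ does. By (M4), the
$p$-curvature of $E_{\pi_x(i)}$ at $x$ has exponent $\nu(\theta_i)$. By
(M3), so does that of $V_{\pi_x(i)}$. Together with
Proposition~\ref{prop:perm}, this proves the Main Theorem.\qed

\section{Application to the conjectures of Grothendieck and Katz}

\subsection{An arithmetic criterion for unitarity}

\begin{definition}\label{def:geom}
A connection $V$ on a smooth connected complex variety $S$ is \emph{of
geometric origin} if there is a dense open set $U\subset S$ such that each
composition factor of $V_{|U}$ is a direct summand of $H^n_{\dR}(X/U)$, for
some $n$ and some smooth projective morphism $X\to U$.
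\end{definition}

One can take $U$ affine and each $X$ connected, hence of pure dimension.
Such connections have regular singularities. By the K\"unneth formula and
Poincar\'e duality, they form a class stable under subquotients, duals and
tensor products.

\begin{corollary}\label{cor:unitary}
A semisimple connection of geometric origin is unitary if and only if it
has vanishing $p$-curvatures in degree one.
\end{corollary}

\begin{proof}
Both properties can be checked on a dense open set, and on each irreducible
summand. We may thus assume that the connection is one of the $V_i$ of the
Main Theorem. If it is unitary, the model given by that theorem has the
required property.

Conversely, assume that its $p$-curvatures vanish at the points of degree
one of a model over a ring $R'$. Choose a finitely generated subring of
$\CC$ containing $R$ and $R'$, over which the two models are isomorphic. It
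has a point of degree one, and the images of this point in $\Spec R$ and
$\Spec R'$ have degree one. So the $p$-curvature of $V_i$ vanishes at some
point of degree one of $\Spec R$, and $V_i$ is unitary.
\end{proof}

\subsection{Grothendieck's conjecture}

\begin{theorem}\label{th:Grothendieck}
Let $V$ be a connection of geometric origin with vanishing $p$-curvatures.
Assume that one of the following conditions holds:
\begin{enumerate}
\item the traces of the monodromy of $V$ lie in $\QQ$ or in an imaginary
quadratic field;
\item for each composition factor $V'$ of $V$, the traces of the monodromy
of $V'\otimes V'^\vee$ lie in $\QQ$.
\end{enumerate}
Then $V$ has finite monodromy. If $V$ is semisimple, it is enough to assume
that the $p$-curvatures vanish in degree one.
\end{theorem}

\begin{proof}
Assume first that $V$ is semisimple, with vanishing $p$-curvatures in
degree one. Its local system $\mathcal V$ is unitary, by
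Corollary~\ref{cor:unitary}.

In case (1), the conjugate of $\mathcal V$ by any element of $\Aut(\CC)$ is
semisimple, and has the same character as $\mathcal V$ or as
$\overline{\mathcal V}$. It is therefore unitary. Let $\mathcal V'$ be an
irreducible summand of $\mathcal V$. After shrinking $S$, it is a summand
of some $R^nf_*\CC$. Consider the sum of the isotypic components of
$R^nf_*\CC$ which correspond to the conjugates of $\mathcal V'$. This sum
is unitary. It is also stable under $\Aut(\CC)$, hence defined over $\QQ$,
and its intersection with the image of $R^nf_*\ZZ$ is a lattice preserved
by the monodromy. Its monodromy group is thus discrete and bounded, that
is, finite. The same then holds for $\mathcal V'$, and so for $\mathcal V$.

In case (2), we apply case (1) to $V'\otimes V'^\vee$, and we find that the
projective monodromy of $V'$ is finite. The determinant of an irreducible
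summand of $R^nf_*\CC$ has finite order \cite[4.2.8]{Deligne71}. Hence $V'$
has finite monodromy.

If $V$ is not semisimple, the above shows that its semisimplification has
finite monodromy. The identity component of the Zariski closure of the
monodromy group of $V$ is then unipotent. This closure is the differential
Galois group, since $V$ has regular singularities. We conclude by the
theorem of Andr\'e \cite{Andre} (see also Bost \cite{Bost}), which extends
work of D.~and G.~Chudnovsky: Grothendieck's conjecture holds for every
connection whose differential Galois group has a solvable identity
component.
\end{proof}

\subsection{Katz's conjecture}
Let $V$ be semisimple and of geometric origin, and let $G$ be the Zariski
closure of its monodromy group. The Lie algebra of $G$, with the adjoint
action, defines a subconnection $\fg$ of $V\otimes V^\vee$. This Lie
algebra is semisimple. Indeed, it is reductive, and its image in the
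endomorphisms of each irreducible summand is semisimple by
\cite[4.2.9]{Deligne71}, so that its centre is zero. Every subconnection of
$\fg$ is stable under $G$, hence is an ideal. We write
\[
\fg=\fg^{\mathrm c}\oplus\fg^{\nc},
\]
where the \emph{compact part} $\fg^{\mathrm c}$ is the sum of the unitary
irreducible subconnections of $\fg$, and the \emph{non-compact part}
$\fg^{\nc}$ is the sum of the other ones.

Let $\fa$ be a subbundle of $V\otimes V^\vee$ over a dense open set of $S$.
We say that $\fa$ \emph{contains the $p$-curvatures} (resp.\ \emph{contains
them in degree one}) if, for some model, all the $\psi_x(D)$ are sections
of $\fa_x$ for every closed point $x$ (resp.\ for every closed point of
degree one). Katz proved that $\fg$ contains the $p$-curvatures. He
conjectured that, at the generic point of $S$, it is the smallest algebraic
Lie subalgebra which does so \cite[\S9]{Katz82}.

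\begin{theorem}\label{th:Katz}
At the generic point of $S$, the smallest subbundle of $V\otimes V^\vee$
which contains the $p$-curvatures in degree one is $\fg^{\nc}$. In
particular, Katz's conjecture holds for $V$ if $\fg^{\mathrm c}=0$.
\end{theorem}

\begin{proof}
The $p$-curvature of the connection $\fg$ is $\ad\psi_x$. By
Corollary~\ref{cor:unitary}, it vanishes on $\fg^{\mathrm c}$ at the points
of degree one of a suitable model. We may assume that the Killing form of
$\fg^{\mathrm c}$ is nondegenerate on this model, so that
$\fg^{\mathrm c}_x$ has no centre. At these points, the component of
$\psi_x(D)$ in $\fg^{\mathrm c}_x$ is then zero. Thus $\fg^{\nc}$ contains
the $p$-curvatures in degree one.

Let $\fa$ be any subbundle with this property. Working at the generic
point, set $\fa_0=\fa\cap\fg$, and let $\fa_{k+1}$ be the kernel of the
$\cO$-linear map
\[
\fa_k\longrightarrow(\fg/\fa_k)\otimes\Omega^1_S
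\]
induced by $\nabla$. This decreasing sequence stabilizes at a subconnection
$\fb\subset\fg$, which is an ideal. We shrink $S$ and choose the model in
such a way that there are \'etale coordinates, and that the finitely many
maps used in this construction have locally free cokernels. The
construction then commutes with reduction at $x$.

Let $x$ have degree one. The endomorphism
$\psi_x(\partial_a)=(\nabla_{\partial_a})^p$ is a section of $\fa_{0,x}$.
It commutes with all the $\nabla_{\partial_b}$, that is, it is horizontal.
By induction it is a section of every $\fa_{k,x}$, hence of $\fb_x$. Since
$\fb$ is an ideal, $\ad\psi_x(\partial_a)$ acts by zero on $(\fg/\fb)_x$.
The connection $\fg/\fb$ is semisimple and of geometric origin, so it is
unitary by Corollary~\ref{cor:unitary}. Therefore
$\fg^{\nc}\subset\fb\subset\fa$.
\end{proof}

\begin{remark}\label{rem:left}
Let $V_i$ be an irreducible summand of $H$ with infinite monodromy. If it
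is not unitary, its $p$-curvature is nonzero at every point of degree one
of the model of \S\ref{subsec:choice}, and Grothendieck's conjecture holds
for it. If it is unitary, as in Example~\ref{ex:five}, then one of its
Galois conjugates is not, and the points of degree one give no further
information. By the Main Theorem, the conjecture for $V_i$ is then
equivalent to the Zariski density of the set of closed points $x$ such that
$V_{\pi_x^{-1}(i)}$ is not unitary. This would follow if the $\pi_x$ were
known to be induced by the Frobenius elements acting on the coefficients of
the local systems. Proposition~\ref{prop:perm} only bounds their order.
\end{remark}

\end{document}
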